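\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\var}[1]{\left\Vert #1\right\Vert_{\mathrm{var}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\let\phi=\varphi
\let\epsilon=\varepsilon

\title{Isometries of the Banach--Mazur compactum}
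\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for $n\geq 2$ the only isometries of the Banach--Mazur compactum of $n$-dimensional real normed spaces are the identity and duality. The same holds for isometries between connected open subsets. The proof views the Banach--Mazur distance as a quotient of Hilbert's metric, and combines an argument of Banach--Stone type with Baire category.
\end{abstract}

\section{Introduction}

The distance between two real normed spaces $E$ and $F$ of the same finite dimension, which goes back to Banach and Mazur \cite{Ba}, is
\[
d(E,F):=\log\min\{\|T\|\,\|T^{-1}\|\colon T\colon E\to F\mbox{ is a linear isomorphism}\}.
\]
It turns the set of isometry classes of $n$-dimensional spaces into a compact connected metric space $\BM(n)$, the {\em Banach--Mazur compactum}. Its metric geometry has been studied extensively, see \cite{TJ}. The compactum has one evident symmetry: as $d(E^*,F^*)=d(E,F)$, duality is an isometry. In this paper we settle the question whether it has any other.

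Questions of this kind have been answered for several related spaces. The isometries of the space of convex bodies were found by Schneider \cite{Sch} and by Gruber and Lettl \cite{GL} for the Hausdorff metric, and by Gruber \cite{Gr1} for the symmetric difference metric. A Banach space version for the Hausdorff metric appeared recently in \cite{CHLZ}. Lowther showed that the Gromov--Hausdorff space has no isometry other than the identity, see Ivanov and Tuzhilin \cite{IT}. Duality itself has been characterised by Gruber \cite{Gr3}, B\"or\"oczky and Schneider \cite{BS}, and Artstein-Avidan and Milman \cite{AM}. These characterisations use the order between norms, bodies or functions, which is lost on passing to isometry classes. To our knowledge the isometries of $\BM(n)$ had not been determined for any $n\geq 2$.

Our starting point is that $d$ is a quotient of Hilbert's metric on the cone of norms. Isometries of Hilbert's metric are described in, among others, \cite{dlH,W,LRW,KR}, and we take our main idea from the treatment of $C(K)$ by Lemmens, Roelands and Wortel \cite[Section 4]{LRW}. They use the logarithm to pass to the variation norm on $C(K)/\R\mathbf{1}$. They then identify the extreme points of the dual unit ball as the measures $\delta_s-\delta_t$, and recover $K$ from the total variation distances between these measures. For $\BM(n)$ the constants have to be replaced by an $n^2$-dimensional space of functions, which comes from the action of $\GL_n$. The part of $\delta_s-\delta_t$ is then played by measures with $n^2+1$ atoms, which we call circuits. There is one further obstacle. In \cite{LRW} the Mazur--Ulam theorem supplies a linear map, whose adjoint acts on the extreme points. No such theorem is available for the compact space $\BM(n)$, so we read off the distances between circuits directly from the metric.

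The paper is organised as follows. Section 2 fixes notation and singles out a residual class of norms. In Section 3 we study circuits and express their mutual distances in terms of $d$. Section 4 contains the proof of the main result.

\begin{theorem}\label{thm:global}
If $n\geq 2$, then every distance preserving map $\Phi\colon\BM(n)\to\BM(n)$ is either the identity or the duality map $E\mapsto E^*$. In particular,
\[
\mathrm{Isom}(\BM(n),d)\cong C_2 .
\]
\end{theorem}

The argument is local, and gives the following stronger statement.

\begin{theorem}\label{thm:local}
Let $n,n'\geq 2$, and let $\cU\subseteq \BM(n)$ and $\cU'\subseteq\BM(n')$ be nonempty open sets, with $\cU$ connected. If $\Phi$ is an isometry of $\cU$ onto $\cU'$, then $n=n'$, and either $\Phi(E)=E$ for all $E\in\cU$, or $\Phi(E)=E^*$ for all $E\in \cU$.
\end{theorem}

So the metric on an arbitrarily small neighbourhood of a point remembers which normed space that point is.

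\begin{corollary}\label{cor:germ}
Let $E$ and $F$ be real normed spaces of finite dimensions at least $2$. There is an isometry between open neighbourhoods of $E$ and $F$, in their respective compacta, that sends $E$ to $F$ if and only if $F$ is isometric to $E$ or to $E^*$.
\end{corollary}

\section{Preliminaries}

Throughout, $n\geq 2$ and $m:=n^2$. We write $M_n$ for the real $n\times n$ matrices, $S$ for the projective space of $\R^n$, and $\bar x\in S$ for the line through $x\neq 0$. Vectors are identified with functionals by the standard inner product. Let $\cN$ be the set of norms on $\R^n$ with the topology of uniform convergence on the Euclidean sphere. It is locally compact and $\sigma$-compact. The class of $p\in\cN$ in $\BM(n)$ is denoted by $[p]$, and the dual norm by $p^*$. The map $p\mapsto[p]$ is continuous and open.

For $p,q\in\cN$ the quotient $q/p$ is a continuous function on $S$, and {\em Hilbert's metric} is given by
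\[
d_H(q,p):=\log\bigl(\max(q/p)\max(p/q)\bigr)=\var{\log (q/p)},
\]
where $\var{f}:=\max f-\min f$ is the {\em variation norm}. The Banach--Mazur distance between $[q]$ and $[p]$ is
\[
d(q,p)=\min_{T\in\GL_n}d_H(q,p\circ T).
\]
A matrix $T$ that attains the minimum is called {\em optimal for $(q,p)$}. If $q$ and $p$ range over a compact subset of $\cN$, then the optimal matrices with $|\det T|=1$ stay in a compact subset of $\GL_n$.

We shall use the following elementary formula. If $h,f\in C(S)$, and $X$ and $Y$ are the sets on which $h$ attains its maximum and its minimum, then
\begin{equation}\label{eq:danskin}
\var{h-tf}=\var{h}-t\bigl(\min_X f-\max_Y f\bigr)+o(t)\quad\mbox{as }t\downarrow 0.
\end{equation}
We also need the continuity of subgradients, see \cite[Theorem 24.5]{Ro}: if $p_k\to p$, $x_k\to x$ and $\xi_k\in\partial p_k(x_k)$, then every cluster point of $(\xi_k)$ lies in $\partial p(x)$. In particular, $\nabla p_k\to\nabla p$ almost everywhere. If $g$ is continuous, even, positively homogeneous and positive away from $0$, then the largest convex function below $g$ is a norm, which we denote by $\conv g$.

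Call a norm {\em round} if it is smooth and strictly convex. Round norms are dense in $\cN$, and the dual of a round norm is round. Let $p$ be round. For $s\in S$ choose $x_s\in s$ with $p(x_s)=1$ and put $\xi_s:=\nabla p(x_s)$. Then $|\xi_s|\leq p$, with equality only on the line $s$. The matrix
\[
\Pi(s)=\Pi_p(s):=x_s\xi_s^{\top}
\]
does not depend on the choice of $x_s$. It is a projection onto $s$, so it has trace $1$, and it depends continuously on $s$. For $A\in M_n$ define $\ell_A\in C(S)$ by
\[
\ell_A(s):=\tr(A\Pi(s))=\xi_s(Ax_s).
\]
Note that $\ell_I=\mathbf{1}$. The next lemma says that, to first order at $p$, the set $\log\cN$ contains all directions in $C(S)$, and that $\GL_n$ moves it in the directions $\ell_A$.

\begin{lemma}\label{lem:first}
Let $p$ be a round norm.
\begin{enumerate}[(i)]
\item As $r\to p$ in $\cN$ and $A\to 0$ in $M_n$, we have, uniformly on $S$,
\[
\log\frac{r\circ(I+A)}{r}=\ell_A+o(\|A\|).
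\]
\item If $f\in C(S)$ and $r_t:=\conv(pe^{tf})$, then $\log (r_t/p)=tf+o(t)$ uniformly on $S$ as $t\downarrow 0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $x=x_s$ we have $\zeta(Ax)\leq r(x+Ax)-r(x)\leq\zeta'(Ax)$, where $\zeta\in\partial r(x)$ and $\zeta'\in\partial r(x+Ax)$. Both subgradients tend to $\xi_s$, uniformly in $s$, and (i) follows.

For (ii) let $\eta>0$. By compactness there is $c>0$ such that $|\xi_s(x_u)|\leq 1-c$ whenever $f(u)\leq f(s)-\eta$. So for all small $t$ and all $s\in S$, the seminorm $e^{t(f(s)-\eta)}|\xi_s|$ lies below $pe^{tf}$, and hence below $r_t$. Evaluating at $x_s$ gives $t(f-\eta)\leq\log(r_t/p)\leq tf$.
\end{proof}

\begin{definition}\label{def:generic}
A norm $p$ is {\em generic} if it has the following properties.
\begin{enumerate}[(G1)]
\item $p$ is round.
\item If $T\in\GL_n$ and $p\circ T=p$ on a nonempty open subset of $\R^n$, then $T=\pm I$.
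\item If a polynomial $Q(x,\xi)$ is homogeneous of degree $2$ in each of $x$ and $\xi$, and $Q(x,\nabla p(x))=0$ for all $x\neq 0$, then $Q=0$.
\item If $U^+,U^-\subseteq S$ are open and $\conv\Pi(U^+)$ meets $\conv\Pi(U^-)$, then $B=0$ is the only matrix with $\ell_B\geq 0$ on $U^+$ and $\ell_B\leq 0$ on $U^-$.
\end{enumerate}
\end{definition}

These properties depend only on $[p]$. That most norms satisfy (G1) goes back to Klee \cite{Kl}.

\begin{proposition}\label{prop:generic}
The classes of generic norms form a dense $G_\delta$ subset of $\BM(n)$.
\end{proposition}
\begin{proof}
We show that the non-generic norms form a countable union of closed nowhere dense subsets of $\cN$. This suffices: their image in $\BM(n)$ is then $\sigma$-compact, and its complement is dense by Baire's theorem in $\cN$.

For each $k$, the norms whose unit sphere contains a segment of Euclidean length at least $1/k$ form a closed set, and so do their duals. These sets contain no round norm, so they are nowhere dense. This deals with (G1).

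Let $U$ belong to a countable base of $\R^n\setminus\{0\}$, and let $\mathcal{K}$ belong to a countable cover of $\GL_n\setminus\{\pm I\}$ by compact subsets. The norms $p$ such that $p\circ T=p$ on $U$ for some $T\in\mathcal{K}$ form a closed set. So do the norms $p$ for which some nonzero $Q$ as in (G3) satisfies $Q(x,\nabla p(x))=0$ almost everywhere. To see that both sets are nowhere dense, let $p_0$ be round. Choose pairwise non-proportional vectors $x_1,\ldots,x_N$, with $N\geq m$ and $x_1,\ldots,x_{n+1}\in U$, such that $\max_j|\nabla p_0(x_j)(\cdot)|$ is close to $p_0$. Perturb the functionals $\nabla p_0(x_j)$ slightly to functionals $\xi_j$ whose $nN$ coordinates are algebraically independent over $\mathbb{Q}$. Then $p:=\max_j|\xi_j|$ is close to $p_0$, and $p=\xi_j$ near $x_j$.

Suppose that $p\circ T=p$ on $U$. Then $\xi_j=\pm\xi_{\tau(j)}\circ T$ for $j\leq n+1$ and some injective map $\tau$. For a set $J$ of $n$ indices let $D_J$ be the determinant of $(\xi_j)_{j\in J}$. If $J\neq J'$ are two such subsets of $\{1,\ldots,n+1\}$, then
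\[
D_JD_{\tau(J')}=\pm D_{J'}D_{\tau(J)}.
\]
By algebraic independence this is an identity of polynomials. The determinants are irreducible and pairwise non-proportional polynomials, so $\tau(J)=J$ for every $J$. Hence $\xi_j\circ T=\pm\xi_j$ for $j\leq n+1$. As any $n$ of these functionals are independent, $T=\pm I$. Next suppose that $Q(x,\nabla p(x))=0$ almost everywhere. Then $Q(\cdot,\xi_j)$ vanishes near $x_j$, and hence identically. No nonzero quadratic form vanishes at all the $\xi_j$, so $Q=0$. This deals with (G2) and (G3).

For (G4), fix compact sets $F^\pm$ and open sets $U^\pm$ with $F^\pm\subseteq U^\pm\subseteq S$, each a finite union of balls from a countable family. For $p\in\cN$ put
\[
\Gamma_p^\pm:=\{x\xi^\top\colon \bar x\in F^\pm,\ p(x)=1,\ \xi\in\partial p(x)\}.
\]
Let $\mathcal{B}$ be the set of norms $p$ such that
\begin{enumerate}[(a)]
\item $\conv\Gamma_p^+$ meets $\conv\Gamma_p^-$, and
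\item there is $B\neq 0$ with $\pm\nabla p(x)(Bx)\geq 0$ for almost all $x$ with $\bar x\in U^\pm$.
\end{enumerate}
The set $\mathcal{B}$ is closed by the continuity of subgradients. A round norm fails (G4) if and only if it lies in one of these countably many sets. It remains to show that $\mathcal{B}$ has empty interior.

Suppose that a round norm $p_0$ is an interior point of $\mathcal{B}$. By (a) there is a finite relation $\sum_i\lambda_ix_i\xi_i^\top=0$, where $p_0(x_i)=1$, $\xi_i=\nabla p_0(x_i)$, the $\lambda_i$ are nonzero and of both signs, and $\bar x_i\in F^\pm$ if $\pm\lambda_i>0$. Choose $p\in\mathcal{B}$ whose unit ball is a polytope that is inscribed in the unit ball of $p_0$ and has every $x_i$ as a vertex. Let $B$ be as in (b) for $p$.

Consider $x=x_i$ with $\lambda_i>0$. Let $\eta_1,\ldots,\eta_k$ be the functionals, equal to $1$ at $x$, that define the facets through $x$, and put $\sigma:=\max_j\eta_j$. Then $p=\sigma$ near $x$, so (b) and continuity give
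\begin{equation}\label{eq:cone}
\eta_j(Bz)\geq 0\quad\mbox{whenever }\eta_j(z)=\sigma(z),
\end{equation}
for all $z$ near $x$. The functional $\xi_i$ attains its maximum over the polytope only at $x$, so it is a combination of the $\eta_j$ with strictly positive coefficients. Thus $\xi_i(Bx_i)\geq 0$. Likewise $\xi_i(Bx_i)\leq 0$ if $\lambda_i<0$. As $\sum_i\lambda_i\xi_i(Bx_i)=0$, all these numbers vanish. Hence $\eta_j(Bx)=0$ for every $j$, and so $Bx=0$. By applying \eqref{eq:cone} to $x+\epsilon z$ we now see that it holds for all $z\in\R^n$.

It follows that $t\mapsto\sigma(e^{-tB}z)$ is nonincreasing. So for $t\geq 0$ the map $e^{-tB}$ is a contraction for the polyhedral norm $\max_j|\eta_j|$, and therefore $\tr B\geq 0$. The same reasoning at a point with $\lambda_i<0$ gives $\tr B\leq 0$. Thus the contractions $e^{-tB}$ preserve volume, and are isometries. A polyhedral norm has only finitely many isometries, so $B=0$, a contradiction.
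\end{proof}

\section{Circuits of generic norms}

In this section $p$ is a fixed generic norm. Taking $U^+=U^-$ in (G4) shows that
\begin{equation}\label{eq:nowhere}
\{s\in S\colon \ell_B(s)=0\}\mbox{ is nowhere dense for every }B\neq 0.
\end{equation}
We say that $k\geq m$ points of $S$ are in {\em general position} if any $m$ of the corresponding matrices $\Pi(s)$ form a basis of $M_n$. By \eqref{eq:nowhere}, such $k$-tuples form a dense open subset of $S^k$.

\begin{definition}
A {\em circuit} is a signed measure $\mu$ on $S$, supported on $m+1$ points in general position, such that $\int\Pi\,d\mu=0$ and the total variation norm $\|\mu\|$ equals $2$.
\end{definition}

Any $m+1$ points in general position support exactly two circuits, $\pm\mu$, and each of the points is an atom. Taking traces shows that $\mu(S)=0$, so $\mu^+$ and $\mu^-$ are probability measures. Let $\cC$ be the set of circuits. We regard two circuits as close if their atoms are close and have the same signs. The map that sends $(s_0,\ldots,s_m)$ to the circuit on these points that is positive at $s_0$ is then a local homeomorphism from a dense open subset of $S^{m+1}$ onto $\cC$.

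\begin{remark}
The dual of $(C(S),\var{\cdot})$ modulo $\{\ell_A\colon A\in M_n\}$ consists of the measures with $\int\Pi\,d\mu=0$, with norm $\frac12\|\cdot\|$. Circuits are extreme points of its unit ball. They are the analogues of the measures $\delta_s-\delta_t$ in \cite{LRW}.
\end{remark}

For $q\in\cN$, the {\em contact sets} $X(q)$ and $Y(q)$ are the subsets of $S$ on which $q/p$ attains its maximum and its minimum, respectively. We say that $q$ {\em carries} a circuit $\mu$ if $\supp\mu^+\subseteq X(q)$ and $\supp\mu^-\subseteq Y(q)$. The norm $q$ is {\em in position} if $I$ is optimal for $(q,p)$, and {\em in unique position} if the optimal matrices are precisely the nonzero multiples of $I$. In the latter case, the only members of $[q]$ in position are the multiples of $q$. By (G2), $p$ itself is in unique position.

\begin{definition}
A class is {\em simple} if it has a member $q$ in unique position such that $X(q)=\supp\mu^+$ and $Y(q)=\supp\mu^-$ for some circuit $\mu$. We then write $\kappa[q]:=\mu$. The set of simple classes is denoted by $\cS$.
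\end{definition}

Our first aim is to show that most classes are simple. Gruber \cite{Gr2} proved a result in the same spirit on the contact points of a typical convex body with its minimal ellipsoid. The first assertion below is a known optimality condition of John type, compare \cite{Le,GK}.

\begin{lemma}\label{lem:john}
If $q$ is in position, then $\conv\Pi(X(q))$ meets $\conv\Pi(Y(q))$. Moreover, for all open sets $U^+\supseteq X(q)$ and $U^-\supseteq Y(q)$ there is a circuit $\mu$ with $\supp\mu^\pm\subseteq U^\pm$.
\end{lemma}
\begin{proof}
If the two compact convex sets are disjoint, then there is $A\in M_n$ with $\min_{X(q)}\ell_A>\max_{Y(q)}\ell_A$. By Lemma \ref{lem:first}(i) and \eqref{eq:danskin} we get $d_H(q,p\circ(I+tA))<d_H(q,p)$ for small $t>0$, which is impossible.

It now follows from (G4) that $\Pi(U^+)\cup-\Pi(U^-)$ lies in no closed half-space bounded by a hyperplane through $0$. So $0$ is an interior point of the convex hull of finitely many of its elements. After a small perturbation the corresponding points of $S$ are in general position. By Carath\'eodory's theorem, $0$ is a convex combination of $m+1$ of these elements, and this gives the circuit.
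\end{proof}

A circuit pins down the optimal matrix, in the following quantitative sense.

\begin{lemma}\label{lem:sharp}
Let $q$ be in unique position and $\mu\in\cC$. There is $c>0$ such that the following holds for all $(\tilde q,r,\nu)\in\cN\times\cN\times\cC$ sufficiently close to $(q,p,\mu)$. Every optimal matrix for $(\tilde q,r)$ is a multiple of a matrix $I+A$ with $\tr A=0$, where $A\to 0$ as $(\tilde q,r)\to(q,p)$. If $\tilde q$ carries $\nu$, then
\begin{equation}\label{eq:sharp}
d(\tilde q,r)\geq d_H(\tilde q,p)-d_H(r,p)+c\|A\|.
\end{equation}
In particular, if $\tilde q$ carries $\nu$, then $\tilde q$ is in unique position.
\end{lemma}
\begin{proof}
As $(\tilde q,r)\to(q,p)$, the optimal matrices with $|\det T|=1$ can only accumulate at optimal matrices for $(q,p)$, that is, at $\pm I$. This proves the first assertion.

For every $A\in M_n$ we have
\[
\max_{\supp\mu^-}\ell_A-\min_{\supp\mu^+}\ell_A\geq-\int\ell_A\,d\mu=0 .
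\]
Equality forces $\ell_A$ to be constant on $\supp\mu$, so that $A$ is a multiple of $I$. By compactness there is $c>0$ with the following property. For all $A$ with $\tr A=0$ and all $\nu$ near $\mu$, there are $s\in\supp\nu^+$ and $u\in\supp\nu^-$ with $\ell_A(u)-\ell_A(s)\geq 2c\|A\|$. If $I+A$ is optimal for $(\tilde q,r)$, then Lemma \ref{lem:first}(i) gives
\begin{equation}\label{eq:expand}
d(\tilde q,r)=\var{\log(\tilde q/p)-\log(r/p)-\ell_A}+o(\|A\|).
\end{equation}
Comparing the values of this function at $s$ and $u$ yields \eqref{eq:sharp}. For $r=p$ we have $d(\tilde q,p)\leq d_H(\tilde q,p)$, and so $A=0$.
\end{proof}

\begin{lemma}\label{lem:unique}
The classes that have a member in unique position are dense in $\BM(n)$.
\end{lemma}
\begin{proof}
Let $q\in\cN$ with $D:=d(q,p)>0$, and let $0<\eta<D$. The set
\[
\mathcal{T}:=\{T\in\GL_n\colon p\circ T\leq q\le e^Dp\circ T\}
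\]
is nonempty and compact. Choose $T\in\mathcal{T}$ that minimises the integral of $\max\{q,e^\eta p\circ T\}$ over the Euclidean sphere, and put $q_1:=\max\{q,e^\eta p\circ T\}$. Then
\[
q\leq q_1\leq e^\eta q\quad\mbox{and}\quad e^\eta p\circ T\leq q_1\leq e^Dp\circ T.
\]
So $d(q_1,q)\leq\eta$. By the triangle inequality, $d(q_1,p)=D-\eta$, and $T$ is optimal for $(q_1,p)$.

Let $T'$ be another optimal matrix, scaled so that $e^\eta p\circ T'\leq q_1\leq e^Dp\circ T'$. Then $T'\in\mathcal{T}$ and $\max\{q,e^\eta p\circ T'\}\leq q_1$. By the choice of $T$ these two norms are equal. Hence $p\circ T'=p\circ T$ on the open set $\{q<e^\eta p\circ T\}$, which is nonempty because $d_H(q,p\circ T)=D$. By (G2) we get $T'=\pm T$, so $q_1\circ T^{-1}$ is in unique position.
\end{proof}

\begin{lemma}\label{lem:perturb}
Let $q$ be in unique position and let $\cV$ be an open neighbourhood of $[q]$. There are open sets $U^+\supseteq X(q)$ and $U^-\supseteq Y(q)$ such that every circuit $\mu$ with $\supp\mu^\pm\subseteq U^\pm$ belongs to $\kappa(\cS\cap\cV)$.
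\end{lemma}
\begin{proof}
We first find a norm $q_1$ in unique position, with $[q_1]\in\cV$, whose contact sets contain open neighbourhoods $U^+$ of $X(q)$ and $U^-$ of $Y(q)$. If $q$ is a multiple of $p$, take $q_1=p$ and $U^\pm=S$. Otherwise scale $q$ so that $p\leq q\leq e^Dp$, where $D=d(q,p)>0$. For $0<2\eta<D$ put
\[
q_1:=\conv\min\bigl\{\max\{q,e^\eta p\},\,e^{D-\eta}p\bigr\}.
\]
Then $e^{-\eta}q\leq q_1\leq e^\eta q$ and $e^\eta p\leq q_1\leq e^{D-\eta}p$. So $[q_1]\in\cV$ if $\eta$ is small. If $T$ is optimal for $(q_1,p)$, then $d_H(q,p\circ T)\leq 2\eta+(D-2\eta)=D$, so $T$ is a multiple of $I$. Thus $q_1$ is in unique position.

On the open set $U^-:=\{q/p<e^\eta\}$, which contains $Y(q)$, we have $q_1=e^\eta p$. If $s\in X(q)$, then each subgradient of $q$ at $x_s$ is a subgradient of $e^Dp$, so it equals $e^D\xi_s$. Hence the open set $U^+:=\{s\colon q^*(\xi_s)<e^{\eta-D}\}$ contains $X(q)$. For $s\in U^+$ the seminorm $e^{D-\eta}|\xi_s|$ lies below both $q$ and $e^{D-\eta}p$, and therefore below $q_1$. So $q_1=e^{D-\eta}p$ on $U^+$, as required.

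Now let $\mu$ be a circuit with $\supp\mu^\pm\subseteq U^\pm$, and let $\delta>0$. Let $p_1$ be the norm whose unit ball is the convex hull of the unit ball of $p$ and the points $\pm e^\delta x_u$, $u\in\supp\mu^-$. By strict convexity, $e^{-\delta}p\leq p_1\leq p$, with equality on the left precisely on $\supp\mu^-$. Put
\[
r:=\max\Bigl\{p_1,\ \max_{s\in\supp\mu^+}e^\delta|\xi_s|\Bigr\}.
\]
As $|\xi_s(x_u)|<1$ for $s\neq u$, we have $X(r)=\supp\mu^+$ and $Y(r)=\supp\mu^-$ if $\delta$ is small. For $t>0$ the norm $q_1+tr$ has the same contact sets as $r$. For small $t$ its class lies in $\cV$, and it is in unique position by Lemma \ref{lem:sharp} applied to $q_1$.
\end{proof}

\begin{proposition}\label{prop:simple}
The set $\cS$ is a dense $G_\delta$ subset of $\BM(n)$. The map $\kappa\colon\cS\to\cC$ is continuous and open, and $\kappa(\cS\cap\cV)=\cC$ for every open neighbourhood $\cV$ of $[p]$.
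\end{proposition}
\begin{proof}
Density follows from Lemmas \ref{lem:unique}, \ref{lem:perturb} and \ref{lem:john}. Lemma \ref{lem:perturb} also shows that $\kappa$ is open and, for $q=p$, gives the last assertion.

Let $[q]$ be simple, with $q$ in position, and let $s_0,\ldots,s_m$ be the atoms of $\mu=\kappa[q]$. For each $j$ there is $A_j\in M_n$ such that $\ell_{A_j}(s_i)$ has the sign of $\mu(\{s_i\})$ for all $i\neq j$. Choose small disjoint neighbourhoods $U_i$ of the $s_i$ on which these signs persist. By the first assertion of Lemma \ref{lem:sharp}, every class near $[q]$ has a member $\tilde q$ that is in position and close to $q$. So $X(\tilde q)$ lies in the union of the $U_i$ with $\mu(\{s_i\})>0$, and $Y(\tilde q)$ lies in the union of the others. If some $U_j$ contained no contact point, then $\ell_{A_j}$ would be positive on $X(\tilde q)$ and negative on $Y(\tilde q)$, contrary to Lemma \ref{lem:john}. Choosing one contact point in each $U_i$, we obtain a circuit close to $\mu$ that is carried by $\tilde q$. Hence $\tilde q$ is in unique position by Lemma \ref{lem:sharp}.

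This proves that $\kappa$ is continuous. Consider the classes with a member in unique position that carries a circuit, and whose contact points can be covered by $m+1$ sets of diameter less than $1/k$. Let $\mathcal{O}_k$ be the interior of this set of classes. We have just shown that $\cS\subseteq\mathcal{O}_k$ for all $k$. A class in $\bigcap_k\mathcal{O}_k$ has at most $m+1$ contact points and carries a circuit, so it is simple.
\end{proof}

We can now recover the total variation distances between circuits from the metric.

\begin{proposition}\label{prop:formula}
Let $[q_1],[q_2]\in\cS$, put $\mu_i:=\kappa[q_i]$, and let $a_1,a_2\geq 0$. Then
\[
\tfrac12\|a_1\mu_1+a_2\mu_2\|=\max\Bigl\{0,\ \limsup_{[r]\to[p],\ [r]\neq[p]}\ \sum_{i=1}^2 a_i\,\frac{d(q_i,p)-d(q_i,r)}{d(r,p)}\Bigr\}.
\]
\end{proposition}
\begin{proof}
We may assume that $q_1$ and $q_2$ are in position. Write $\mu(f):=\int f\,d\mu$ and $\lambda:=a_1\mu_1+a_2\mu_2$. As $\lambda(S)=0$, we have $\lambda(f)\leq\frac12\|\lambda\|\var{f}$ for all $f\in C(S)$.

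Let $[r]\to[p]$. Take $r$ in position and scaled so that $\phi:=\log(r/p)$ has minimum $0$. Then $\var{\phi}=d(r,p)$ and $r\to p$. Let $I+A$, with $\tr A=0$, be optimal for $(q_i,r)$. Since $d(q_i,r)\leq d(q_i,p)+d(r,p)$, inequality \eqref{eq:sharp} gives $\|A\|\leq 2d(r,p)/c$. Integrating the function in \eqref{eq:expand} against $\mu_i$, and using $\mu_i(\ell_A)=0$, we get
\[
d(q_i,r)\geq d(q_i,p)-\mu_i(\phi)+o(d(r,p)).
\]
So the upper limit is at most $\frac12\|\lambda\|$.

For the opposite inequality we may assume that $\lambda\neq 0$. Choose $f\in C(S)$ with $0\leq f\leq 1$ and $\lambda(f)=\frac12\|\lambda\|$, and let $r_t$ be as in Lemma \ref{lem:first}(ii). Then $d(r_t,p)\leq t+o(t)$. By general position, the restrictions of the functions $\ell_A$ to $\supp\mu_i$ are exactly the functions on this set that are annihilated by $\mu_i$. So there is $A_i\in M_n$ such that $f+\ell_{A_i}$ equals $\mu_i(f)$ on $X(q_i)$ and $0$ on $Y(q_i)$. By Lemma \ref{lem:first} and \eqref{eq:danskin},
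\begin{align*}
d(q_i,r_t)&\leq d_H(q_i,r_t\circ(I+tA_i))\\
&=\var{\log(q_i/p)-t(f+\ell_{A_i})}+o(t)=d(q_i,p)-t\mu_i(f)+o(t).
\end{align*}
Hence $\sum_ia_i(d(q_i,p)-d(q_i,r_t))\geq \frac t2\|\lambda\|+o(t)$. In particular $[r_t]\neq[p]$ for small $t>0$, and the upper limit is at least $\frac12\|\lambda\|$.
\end{proof}

\section{Isometries of the compactum}

Let $\Phi$ be an isometry of an open set $\cU\subseteq\BM(n)$ onto an open set $\cU'\subseteq\BM(n')$. Replacing $\Phi$ by its inverse if necessary, we assume that $2\leq n'\leq n$. As $\Phi$ is a homeomorphism, Proposition \ref{prop:generic} shows that there is a dense set of $[p]\in\cU$ for which both $[p]$ and $[p']:=\Phi[p]$ are generic. Until the proof of Theorem \ref{thm:local} we fix such a pair $p,p'$, and mark the objects belonging to $p'$ with a prime.

The first lemma is our substitute for the adjoint of a linear isometry. It uses the fact that analytic sets have the Baire property \cite[Theorem 21.6]{Ke}.

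\begin{lemma}\label{lem:adjoint}
There are a residual set $\mathcal{G}\subseteq\cC$ with $\mathcal{G}=-\mathcal{G}$, and a map $\mu\mapsto\mu'$ from $\mathcal{G}$ to $\cC'$, such that
\begin{equation}\label{eq:isom}
\|a\mu+b\nu\|=\|a\mu'+b\nu'\|\quad\mbox{for all }\mu,\nu\in\mathcal{G}\mbox{ and }a,b\in\R.
\end{equation}
\end{lemma}
\begin{proof}
By Proposition \ref{prop:simple}, $\cS\cap\cU$ is a Polish space, and
\[
\mathcal{R}:=\{[q]\in\cS\cap\cU\colon\Phi[q]\in\cS'\}
\]
is a dense $G_\delta$ subset of it. The set $\kappa(\mathcal{R})$ is analytic. If it were not residual, it would therefore be meagre in some nonempty open set $\mathcal{W}\subseteq\cC$. The map $\kappa\colon\cS\cap\cU\to\cC$ is continuous, open and onto, so preimages of meagre sets are meagre. Thus $\mathcal{R}$ would be meagre in the nonempty open set $\kappa^{-1}(\mathcal{W})$, which contradicts Baire's theorem.

Put $\mathcal{G}:=\kappa(\mathcal{R})\cap-\kappa(\mathcal{R})$. For $\mu\in\mathcal{G}$ choose $[q]\in\mathcal{R}$ with $\kappa[q]=\mu$, and define $\mu':=\kappa'(\Phi[q])$. Proposition \ref{prop:formula} gives \eqref{eq:isom} for $a,b\geq 0$. Taking $\nu=-\mu$ and $a=b=1$ shows that $(-\mu)'=-\mu'$, and the general case follows.
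\end{proof}

In \cite{LRW} a point $s$ is recovered from the family of extreme points $\delta_s-\delta_t$ that share it. In the same way we now look at a family of circuits with $m$ atoms in common.

\begin{proposition}\label{prop:linear}
We have $n=n'$, and there is a linear bijection $\Lambda\colon M_n\to M_n$ with $\Lambda(\Pi(S))\subseteq\Pi'(S)$.
\end{proposition}
\begin{proof}
By the Kuratowski--Ulam theorem \cite[Theorem 8.41]{Ke} there are points $s_1,\ldots,s_m\in S$ and a residual set $\Sigma\subseteq S$ with the following property. For each $s\in\Sigma$ the points $s,s_1,\ldots,s_m$ are in general position, and the two circuits they support lie in $\mathcal{G}$. For $s\in S$ write
\[
\Pi(s)=\sum_{i=1}^mc_i(s)\Pi(s_i).
\]
Then $c_i=\ell_{B_i}$ for a basis $B_1,\ldots,B_m$ of $M_n$, and $\sum_ic_i=\mathbf{1}$. For $s\in\Sigma$ all $c_i(s)$ are nonzero, and
\[
\nu_s:=\delta_s-\sum_{i=1}^mc_i(s)\delta_{s_i}
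\]
is a positive multiple of a circuit $\mu\in\mathcal{G}$. Let $\nu'_s$ be the same multiple of $\mu'$.

By \eqref{eq:nowhere} we can fix $s_0\in\Sigma$ such that the numbers $1,|c_1(s_0)|,\ldots,|c_m(s_0)|$ are distinct. Again by \eqref{eq:nowhere}, the set $\Sigma_0$ of those $s\in\Sigma$ for which the $m$ ratios $c_i(s)/c_i(s_0)$ are distinct is dense in $S$. Let $s\in\Sigma_0$, and note that $s\neq s_0$. From \eqref{eq:isom} we get
\begin{equation}\label{eq:kinks}
1+|b|+\sum_{i=1}^m|c_i(s)+bc_i(s_0)|=\sum_{u\in S'}\bigl|\nu_s'(\{u\})+b\,\nu_{s_0}'(\{u\})\bigr|\quad\mbox{for all }b\in\R.
\end{equation}
Both sides are piecewise linear in $b$. On the left the slope jumps at $m+1$ distinct places: by $2$ at $0$, and by $2|c_i(s_0)|$ at $-c_i(s)/c_i(s_0)$. On the right, each atom $u$ of $\nu'_{s_0}$ contributes a jump of $2|\nu_{s_0}'(\{u\})|$ at $-\nu_s'(\{u\})/\nu'_{s_0}(\{u\})$, and there are no other jumps.

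As $\nu'_{s_0}$ has $m'+1\leq m+1$ atoms, we find that $m'=m$ and that the atoms correspond bijectively to the jumps. So there are atoms $u_1,\ldots,u_m$ of $\nu'_{s_0}$ and signs $\epsilon_i$ with $\nu'_{s_0}(\{u_i\})=-\epsilon_ic_i(s_0)$. These do not depend on $s$, because the sizes of the jumps are distinct. The places of the jumps then give $\nu'_s(\{u_i\})=-\epsilon_ic_i(s)$ for $i=1,\ldots,m$. The measure $\nu_s'$ has exactly one more atom, say $\theta(s)$, and its mass is $\pm1$ by \eqref{eq:kinks} with $b=0$.

Define $\Lambda$ by $\Lambda(\Pi(s_i)):=\epsilon_i\Pi'(u_i)$. It is a bijection, as the atoms of $\nu'_{s_0}$ are in general position. The relation $\int\Pi'\,d\nu'_s=0$ now reads
\[
\Lambda(\Pi(s))=\pm\Pi'(\theta(s))\quad\mbox{for all }s\in\Sigma_0.
\]
By density, $\Lambda(\Pi(S))$ is contained in the union of the compact sets $\Pi'(S)$ and $-\Pi'(S)$. These are disjoint, as the trace shows. Since $S$ is connected, $\Lambda$ or $-\Lambda$ has the required property.
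\end{proof}

To identify $\Lambda$ we use a theorem of Dieudonn\'e \cite{Di}. It states that a linear bijection of $M_n$ that maps singular matrices to singular matrices has the form $Z\mapsto GZH$ or $Z\mapsto GZ^\top H$, with $G,H\in\GL_n$.

\begin{proposition}\label{prop:point}
We have $[p']=[p]$ or $[p']=[p^*]$.
\end{proposition}
\begin{proof}
Each $2\times2$ minor of $\Lambda(x\xi^\top)$ is a polynomial that is homogeneous of degree $2$ in each of $x$ and $\xi$. It vanishes when $\xi=\nabla p(x)$, because the matrices in $\Pi'(S)$ have rank one. By (G3) it vanishes identically, so $\Lambda$ maps matrices of rank one to matrices of rank one. A singular matrix is a sum of at most $n-1$ of these, so Dieudonn\'e's theorem applies. The set $\Pi(S)$ spans $M_n$, and on it $\Lambda$ preserves the trace. Hence $\Lambda$ preserves the trace everywhere, which gives $H=G^{-1}$.

For a round norm $r$ we have
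\[
G\,\Pi_r(S)\,G^{-1}=\Pi_{r\circ G^{-1}}(S)\quad\mbox{and}\quad\Pi_r(S)^\top=\Pi_{r^*}(S).
\]
So $\Pi_{q}(S)\subseteq\Pi_{p'}(S)$, where $q=p\circ G^{-1}$ or $q=p^*\circ G^{-1}$. As $\Pi_q(s)$ has range $s$, it follows that $\Pi_q(s)=\Pi_{p'}(s)$ for every $s\in S$. Now $\Pi_q(\bar x)=x\,(\nabla\log q(x))^\top$, and likewise for $p'$. Thus $\log q$ and $\log p'$ have the same gradient on the connected set $\R^n\setminus\{0\}$, and $p'$ is a multiple of $q$.
\end{proof}

What is left is to show that the same alternative occurs at all points.

\begin{proof}[Proof of Theorem \ref{thm:local}]
The statement is unchanged if $\Phi$ is replaced by its inverse, so we may use the results above. They show that $n=n'$ and that the relatively closed sets
\[
\cU_1:=\{[q]\in\cU\colon\Phi[q]=[q]\}\quad\mbox{and}\quad\cU_2:=\{[q]\in\cU\colon\Phi[q]=[q^*]\}
\]
cover a dense subset of $\cU$. Hence they cover $\cU$.

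Let $\mathcal{D}\subseteq\cN$ be the set of norms that are strictly convex but not smooth. It is convex. It is also dense, since it contains the sum of any polyhedral norm and any Euclidean norm. If $q\in\mathcal{D}$, then $q^*$ is smooth, so $[q]\notin\cU_1\cap\cU_2$.

Every point of $\cU$ has an open neighbourhood $\cV\subseteq\cU$ that is the image of a convex open set $W\subseteq\cN$. The image of $W\cap\mathcal{D}$ is connected and misses $\cU_1\cap\cU_2$, so it lies in $\cU_1$ or in $\cU_2$. As it is dense in $\cV$, the same is true of $\cV$. So the interiors of $\cU_1$ and $\cU_2$ cover $\cU$. They are disjoint because $\mathcal{D}$ is dense. Since $\cU$ is connected, $\cU=\cU_1$ or $\cU=\cU_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global} and Corollary \ref{cor:germ}]
A distance preserving map of a compact metric space into itself is onto, so Theorem \ref{thm:local} applies with $\cU=\cU'=\BM(n)$. Duality is not the identity, as it moves the class of every norm in $\mathcal{D}$. For the corollary, restrict the given isometry to a connected open neighbourhood of $E$, such as the set $\cV$ above, and apply Theorem \ref{thm:local}. The converse is clear.
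\end{proof}

We have treated real normed spaces only. On the compactum of $n$-dimensional complex normed spaces, passing to the conjugate space is a further isometry, and one may expect that together with duality it generates the whole isometry group. Our proof does not cover this case, since Proposition \ref{prop:generic} uses real polytopes and Proposition \ref{prop:point} uses a theorem on real linear maps of $M_n$.

One can also ask about the compactum of affine classes of convex bodies that need not be symmetric. There the polar of a body depends on the choice of a centre, and we do not know whether any isometry other than the identity exists.

\end{document}
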